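\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\renewcommand{\k}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\vs}{\varsigma}
\newcommand{\z}{\zeta}
\newcommand{\om}{\omega}
\newcommand{\Si}{\Sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Th}{\Theta}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
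\def\P{{\mathbb{P}}}
\allowdisplaybreaks

\title{Hydrodynamic limit for area-preserving dynamics\\
of two-dimensional Young diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Markov chains on Young diagrams in which a unit square moves
along the surface to the next stable position, at a rate comparable to
the inverse distance. The height differences form an exclusion process,
in general of non-gradient type, which conserves the particle number and
the center of mass. We scale space by $N$ and time by $N^4$, start from
arbitrary shapes, and prove that the process is tight and that all its
limits solve a nonlinear fourth order equation with a Green--Kubo
mobility. For the simplest rates the mobility is constant, the solution
is unique, and the law of large numbers holds for all times. For all
rates the shape relaxes exponentially fast to the Vershik curve. The
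main step is a characterization of closed forms, which needs no spectral
gap estimate for the area-preserving dynamics.
\end{abstract}

\section{Introduction}

If the atoms of a crystal can only migrate along its surface, the volume
is conserved and the macroscopic shape is expected to obey a parabolic
equation of fourth order \cite{PV}. Such equations have been derived for
interfaces with real-valued heights: by Nishikawa \cite{Ni} for gradient
models, and by Savu \cite{S1}, \cite{S2} for a one-dimensional
non-gradient model with Gaussian equilibrium. The case of discrete
heights was left open in \cite{S1}. The same question arises for
dipole-conserving lattice gases, whose nonlinear fourth order equations
have been obtained and studied heuristically \cite{HLR}, \cite{Me}.

Young diagrams provide a basic discrete model. A configuration
$\eta\in\{0,1\}^{\{1,\ldots,N\}}$ determines the diagram with the
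distinct rows $\{k;\eta_k=1\}$. Its height function, height and area are
$$
\psi_\eta(u)=\sum_{k>u}\eta_k,\qquad K(\eta)=\sum_k\eta_k,\qquad
M(\eta)=\sum_k k\eta_k .
$$
Funaki \cite{F1} proved the equivalence of ensembles for the uniform
measure with $K$ and $M$ fixed, and identified its limit shape with a
Vershik curve \cite{Ve}, \cite{BBE}. His aim was the hydrodynamic limit
for a dynamics in which squares move along the surface, so that both $K$
and $M$ are conserved; see also \cite{F2}. Nagahata \cite{Na} extended
the equivalence of ensembles with a view to the spectral gap of this
dynamics. Hydrodynamic limits are known when squares are created and
destroyed \cite{FS}, \cite{FSX}, but to our knowledge the
area-preserving problem has remained open.

Here we derive the hydrodynamic equation for a class of such dynamics,
with no regularity assumption on the initial shape. We use the entropy
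method of \cite{GPV} and the correctors and closed forms of the
non-gradient method \cite{Va}, \cite{Q}, \cite{FUY}, \cite{KL}. Two
points need new arguments. First, the current is of order $N^{-2}$, and
the equilibrium profiles are not constant, so the current cannot be
compared with the Laplacian of a local function in the usual way. We
take its local weak limit instead, and compute the mean of this limit
from an exact identity. Second, the usual characterization of closed
forms (see \cite{KL}, \cite{BS}) cuts off a potential at the boundary of
a box of size $n$. In our case a change of one boundary site changes the
potential by an amount that may be as large as $o(n^2)$, so a sharp
cut-off is too expensive. We replace it by resampling the sites with a
slowly varying probability.

The model and the results are stated in Section 2. Section 3 collects
some combinatorial facts. Closed forms are treated in Section 4, and
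states with small Dirichlet form in Section 5. The main theorem is
proved in Section 6, and the relaxation to the Vershik curve in
Section 7.

\section{Main results}

Let $\Si=\{0,1\}^\Z$ and $\Si_N=\{0,1\}^{\{1,\ldots,N\}}$. We embed
$\Si_N$ in $\Si$ by adding zeros on the left and ones on the right. We
write $\eta^{x,y}$ for $\eta$ with the sites $x,y$ exchanged, and put
$$
\eta^x=\eta^{x,x+1},\qquad v_x=\eta_x(1-\eta_{x+1}),\qquad
p_x=(1-\eta_x)\eta_{x+1}.
$$
We call $x$ a \emph{valley} if $v_x=1$ and a \emph{peak} if $p_x=1$. If
$x$ is a valley of $\z$, then $\z^x$ is the diagram $\z$ with one square
added. A \emph{terrace} of $\z$ is a pair $(x,y)$ of consecutive
valleys, and $y-x$ is its length. On a terrace,
\begin{equation}\label{eq:word}
(\z_x,\ldots,\z_{y+1})=1\,0^i\,1^j\,0,\qquad i,j\ge1,\quad i+j=y-x.
\end{equation}
The terrace is \emph{straight} if $j=1$ (a flat piece of the diagram) or
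$i=1$ (a staircase), and \emph{bent} otherwise.

Let $\k(\z;x,y)$ be a shift-invariant function of $\z\in\Si$ and of a
terrace $(x,y)$ of $\z$. We assume that there are $r_0\ge1$ and
$0<\k_-\le\k_+<\infty$ such that:
\begin{itemize}
\item[(A1)] $\k(\z;x,y)$ does not depend on the sites beyond the
$r_0$-th valley to the left of $x$, nor on those beyond the $r_0$-th
valley to the right of $y$;
\item[(A2)] $0\le\k\le\k_+$, and $\k\ge\k_-$ on straight terraces.
\end{itemize}
The dynamics on $\Si_N$ is defined as follows. For every $\z\in\Si_N$
and every terrace $(x,y)$ of $\z$, each of the jumps
$$
\z^x\to\z^y\quad\text{and}\quad\z^y\to\z^x\qquad\text{occurs at rate}
\quad\frac{\k(\z;x,y)}{y-x}.
$$
Thus a square moves to the next stable position. The factor $1/(y-x)$ is
the probability that a symmetric random walk started at $x+1$ reaches
$y$ before $x$. The generator $L_N$ is symmetric and conserves $K$ and
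$M$. Let $\eta^N_t$ be the process generated by $N^4L_N$.

Let $\cM$ be the set of measurable functions $\rho:[0,1]\to[0,1]$ with
the weak topology of $L^2(0,1)$, and let $\lan\cdot,\cdot\ran$ be the
inner product of $L^2(0,1)$. The space $\cM$ is compact and metrizable,
and convergence in $\cM$ means uniform convergence of the height
functions $\int_u^1\rho$. Put $\pi^N(\eta)(u)=\eta_{\lceil Nu\rceil}$
and $\rho^N_t=\pi^N(\eta^N_t)$. The profiles $1_{[0,s]}$ and
$1_{[s,1]}$, $0\le s\le1$, are called \emph{frozen}. They are the
profiles of minimal or maximal area for their height. We take
deterministic initial configurations and assume only that
\begin{equation}\label{eq:init}
\rho^N_0\to\rho_0\ \text{ in }\cM,\qquad\rho_0\text{ is not frozen.}
\end{equation}
Let $\cM_0$ be the set of $\rho\in\cM$ with the same integrals
$\int\rho\,du$ and $\int u\rho\,du$ as $\rho_0$. It contains no frozen
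profile.

To define the mobility, let $z\in\Z$. If $(x,y)$ is a terrace of $\z$
with $x\le z<y$, we put
$$
\nabla_zF(\z)=\frac{F(\z^y)-F(\z^x)}{y-x},\qquad\k_z(\z)=\k(\z;x,y).
$$
Both are zero if there is no such terrace. Let $\nu_\a$ be the Bernoulli
measure on $\Si$ with mean $\a\in(0,1)$, and let $\tau_x$ be the shifts.
For a local function $F$, the formal sum $\Ga_F=\sum_x\tau_xF$ has a
well-defined bounded gradient $\nabla_0\Ga_F$. The mobility is given by
the Green--Kubo variational formula
\begin{equation}\label{eq:GK}
\si(\a)=\inf_{F\text{ local}}Q_\a(F),\qquad
Q_\a(F)=E_{\nu_\a}\big[\k_0(1+\nabla_0\Ga_F)^2\big].
\end{equation}
The hydrodynamic equation is
\begin{equation}\label{eq:PDE}
\partial_t\rho=-\partial_u^2\big\{\si(\rho)\,\partial_u^2\mu\big\},
\qquad\mu=\log\frac{\rho}{1-\rho},\qquad u\in(0,1),
\end{equation}
where $\si(\rho)\partial_u^2\mu$ and its derivative vanish at $u=0,1$.
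Put $\cI(\rho)=\int_0^1(\mu'')^2du$ if $\rho\in\cM_0$ and
$\mu\in H^2(0,1)$, and $\cI(\rho)=\infty$ otherwise. A \emph{weak
solution} is a path in $C([0,\infty),\cM)$ starting from $\rho_0$ such
that $\int_0^\infty\cI(\rho_t)dt<\infty$ and
\begin{equation}\label{eq:weak}
\lan\rho_t-\rho_0,H\ran=-\int_0^t\Xi_H(\rho_s)\,ds,\qquad
\Xi_H(\rho):=\int_0^1\si(\rho)\,\mu''H''\,du,
\end{equation}
for all $t\ge0$ and $H\in C^\infty([0,1])$.

\begin{thm}\label{thm:main}
Assume {\rm(A1)}, {\rm(A2)} and \eqref{eq:init}.
\begin{itemize}
\item[{\rm(i)}] The mobility $\si$ is continuous on $(0,1)$, and
$\k_-/3\le\si\le\k_+$.
\item[{\rm(ii)}] The laws of $(\rho^N_t)_{t\ge0}$ are tight in
$D([0,\infty),\cM)$, and every limit point is concentrated on weak
solutions of \eqref{eq:PDE}.
\item[{\rm(iii)}] If $\si$ is constant, the weak solution is unique, and
$\rho^N_t$ converges to it in probability, locally uniformly in $t$.
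This applies to $\k\equiv1$, for which the limit solves
$$
\partial_t\rho=-\partial_u^4\log\frac{\rho}{1-\rho}.
$$
\end{itemize}
\end{thm}

\begin{rem}
{\rm(1)} The profile $\rho_0$ may take only the values $0$ and $1$.
Nevertheless $\rho_t$ is bounded away from $0$ and $1$ for almost every
$t>0$. \newline
{\rm(2)} The choice $\k=0$ on bent terraces is allowed. A square then
only slides along flat pieces and staircases, which are the moves of
Funaki's model. One such choice also has $\si\equiv1$, see Section 6, so
that {\rm(iii)} applies to it. \newline
{\rm(3)} We do not prove uniqueness of weak solutions when $\si$ is not
constant. In that case {\rm(ii)} is a statement about limit points, as
is the theorem of {\rm\cite{S1}} for Gaussian heights. Rates which are
not comparable to the inverse length on straight terraces are not
covered.
\end{rem}

The next result holds for all rates and does not need uniqueness. By
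Lemma 4.2 of \cite{F1}, $\cM_0$ contains exactly one profile of the form
$$
\b(u)=\frac{e^{a+bu}}{1+e^{a+bu}},\qquad a,b\in\R .
$$
Its height function $\psi_\b(u)=\int_u^1\b$ is the Vershik curve in a
box. Let $\tilde\psi^N_t(u)=N^{-1}\psi_{\eta^N_t}(Nu)$ be the scaled
height function.

\begin{cor}\label{cor:V}
Assume {\rm(A1)}, {\rm(A2)} and \eqref{eq:init}. For all $t,\de>0$,
$$
\lim_{N\to\infty}\P\Big(\sup_{u\in[0,1]}
\big|\tilde\psi^N_t(u)-\psi_\b(u)\big|>e^{-\pi^4\k_-t/3}+\de\Big)=0 .
$$
\end{cor}

\section{Moving a square along the surface}

For any two valleys $x,y$ of $\z$, we call the transition
$\z^x\to\z^y$ a \emph{relocation} with \emph{base} $\z$. If $x<y$, then
\begin{equation}\label{eq:tele}
F(\z^y)-F(\z^x)=\sum_{z=x}^{y-1}\nabla_zF(\z).
\end{equation}
Two configurations which agree outside a finite interval, and have the
same $K$ and $M$ in it, are connected by relocations in this interval.
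Indeed, we can repeatedly remove a square belonging only to the first
diagram and add one belonging only to the second.

With respect to the counting measure, the Dirichlet form is
$$
\cD(F,G)=-\sum_{\eta\in\Si_N}F\,L_NG
=\sum_{\z\in\Si_N}\sum_z\k_z\nabla_zF\,\nabla_zG .
$$
We write $\cD(F)=\cD(F,F)$, and $\cD_0$ for the form with $\k\equiv1$.

For a jump from $\eta$ across a terrace $(x,y)$, the interval $[x+1,y]$
meets at most three runs (maximal constant stretches) of $\eta$. Each
run is met by a bounded number of such intervals. Hence, for $R\ge0$,
\begin{equation}\label{eq:count}
\sum_{\substack{(\z;x,y):\ \eta\in\{\z^x,\z^y\}\\ y-x>R}}(y-x)
\le C\,\sharp\{\text{sites in runs of $\eta$ longer than }R/3\}\le CN,
\end{equation}
where the sum is over terraces.

\begin{lem}\label{lem:bent}
A relocation to the right across a bent terrace is the composition of
two relocations to the right across straight terraces, whose lengths add
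up to its length. Each straight relocation is used in this way by at
most two bent ones. In particular $\cD_0\le3\k_-^{-1}\cD$.
\end{lem}

\begin{proof}
In \eqref{eq:word} let $z=x+i$ be the peak, and let $\vartheta=\z^z$. We
go from $\z^x$ to $\z^y$ through $(\vartheta^x)^y$. The first step has
base $\vartheta^x$ and terrace $(z,y)$. The second has base
$\vartheta^y$ and terrace $(x,z)$. Both terraces are straight. Either
step determines $(\z;x,y)$, because $x+1$ is the last occupied site of
$\vartheta^x$ before $z$, and $y$ is the first vacant site of
$\vartheta^y$ after $z+1$. The inequality now follows from
$(s+t)^2/(i+j)\le s^2/i+t^2/j$.
\end{proof}

\begin{lem}\label{lem:path}
Suppose that $\eta_x=1$ and $\eta_{x+k}=0$. There is a sequence
$\eta^{(0)}=\eta,\ldots,\eta^{(k)}=\eta^{x,x+k}$ in which each step adds
one square inside $[x,x+k]$, and such that, for fixed $x,k,i$, the map
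$\eta\mapsto\eta^{(i)}$ is at most two-to-one.
\end{lem}

\begin{proof}
Write $\eta$ on $[x,x+k]$ as a word $1\,w\,0$. First carry the leading
$1$ to the right end, passing one $0$ at each step. Then carry the last
$0$ to the left end, passing one $1$ at each step. In the first phase,
$\eta^{(i)}$ is $w\,0$ with a $1$ inserted after the $i$-th zero. In the
second phase, it is $w\,1$ with a $0$ inserted after the $(k-i)$-th one.
Each of these two rules is injective.
\end{proof}

Let $[x,x+k]$ and $[y,y+k]$ be disjoint subintervals of $[1,N]$. Let
$\tilde\eta=(\eta^{x,x+k})^{y,y+k}$ and
$\mathcal A=\{\eta_x=\eta_{y+k}=1,\ \eta_{x+k}=\eta_y=0\}$. We run the
path of Lemma \ref{lem:path} forwards in the first interval and
backwards in the second. This joins $\eta\in\mathcal A$ to $\tilde\eta$
by $k$ relocations, and the base of the $i$-th one is an at most
four-to-one function of $\eta$. By \eqref{eq:tele} and Schwarz's
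inequality,
\begin{equation}\label{eq:long}
\sum_{\eta\in\mathcal A}\big(\phi(\tilde\eta)-\phi(\eta)\big)^2
\le4k^2N\,\cD_0(\phi).
\end{equation}

\section{Closed forms and the mobility}

In this section $\a\in(0,1)$ is fixed and $\nu=\nu_\a$. We write $E$ and
$\|\cdot\|$ for the expectation and the norm in $L^2(\nu)$, and $E_I$
for the average over the sites in $I$. We put
$\partial_xF(\eta)=F(\eta^x)-F(\eta)$.

For $g\in L^2(\nu)$ let $g_z=\tau_zg$. For valleys $x<y$ of $\z$ let
$$
\xi(\z^x,\z^y)=-\xi(\z^y,\z^x)=\sum_{z=x}^{y-1}g_z(\z).
$$
We call $g$ \emph{closed} if, almost surely, $g_z$ is constant in $z$ on
each terrace and $\xi$ sums to zero along every finite cycle of
relocations. Then $\xi$ extends additively to all pairs of
configurations connected by relocations.

Closedness is equivalent to a countable family of linear identities,
with coefficients independent of $\a$, for integrals of local functions
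with respect to the signed measure $g\,d\nu$. For example, consider a
cycle in an interval $I$ with bases $\z_i\in\{0,1\}^I$. We multiply the
$i$-th term by $1\{\eta|_I=\z_i\}h$, where $h$ is local and does not
depend on $I$, and take expectations. These events have the same
probability for all $i$.

The forms $1$ and $\nabla_0\Ga_F$ are closed. The latter has mean zero
by the ergodic theorem, since its sums between valleys are bounded. The
following converse is the main step of the paper.

\begin{prop}\label{prop:closed}
Every closed $g$ with $E[g]=0$ is a limit in $L^2(\nu)$ of forms
$\nabla_0\Ga_F$ with $F$ local.
\end{prop}

We fix such a $g$ and prepare three lemmas. Constants may depend on $\a$
and $g$, and $o(\cdot)$ refers to $n\to\infty$ with all other parameters
fixed. Let $\La=[-5n,5n]$, and let $K$ and $M$ now denote the sums over
$\La$. Let $\nabla^\La_zF$ be equal to $\nabla_zF$ if the terrace of $z$
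lies in $\La$, and zero otherwise.

\begin{lem}\label{lem:pot}
For every large $A$ there are numbers $b_n=o(n^{5/2})$, and functions
$F=F_n$ and $Z=Z_n$ on $\{0,1\}^\La$, with the following properties.
\begin{itemize}
\item[{\rm(a)}] $|F|\le b_n$, $b_nn^{-3/2}\le Z\le2b_n$, $\|Z\|=o(n)$,
and $v_x|\partial_xF|\le Z$ whenever $x,x+1\in\La$.
\item[{\rm(b)}] $\|\nabla^\La_zF\|\le C_A$ for all $z$.
\item[{\rm(c)}] $\lim_{A\to\infty}\limsup_{n\to\infty}
\max_{|z|\le n}\|\nabla^\La_zF-g_z\|=0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $Y=\max_{-8n\le x<y\le8n}|\sum_{z=x}^{y-1}g_z|$. Since $E[g]=0$, the
ergodic theorem and the maximal inequality give $\|Y\|=o(n)$.

We first build a reservoir of squares. This is a random sequence
$\om^{(m)}$, $|m|\le3An^{3/2}$, of configurations outside $\La$. Each
$\om^{(m+1)}$ is $\om^{(m)}$ with one square added in $(6n,8n]$, and
each $\om^{(m)}$ has density at most $C_A$ with respect to $\nu$.

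Sample $\om$ from $\nu$, and let $d$ be the number of pairs $(s,s+n)$,
$6n<s\le7n$, with $\om_s\ne\om_{s+n}$. We condition on the event
$d\ge\a(1-\a)n$, whose probability tends to one. Order these $d$ pairs
at random, and choose $j_0$ uniformly from
$\{1,\ldots,\lfloor\sqrt n\rfloor\}$. Let $\om^{(jn)}$ be $\om$ with the
first $\lfloor d/2\rfloor+j_0+j$ of these pairs in the state $(0,1)$ and
the others in the state $(1,0)$. Under $\nu$ these states are fair
coins, so the density bound follows from Stirling's formula. Between
$\om^{(jn)}$ and $\om^{(jn+n)}$ we interpolate by Lemma \ref{lem:path}.
The density bound persists, because the pair to be switched is uniform
among at least $cn$ pairs and the maps in that lemma are at most
two-to-one.

For $\eta\in\{0,1\}^\La$ with $|M(\eta)|\le2An^{3/2}+1$, let
$\hat\eta=(\eta,\om^{(-M(\eta))})$. If $K(\eta)=K(\eta')$, then
$\hat\eta$ and $\hat\eta'$ are connected by relocations. Averaging over
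the reservoir, we can therefore define a function $F^0$ by
$$
F^0(\eta')-F^0(\eta)=\mathbb E\big[\xi(\hat\eta,\hat\eta')\big].
$$
We choose the free constant for each $K$ so that $0$ is a median of
$F^0$, given $K$ and $|M|\le An^{3/2}$. If $x$ is a valley of $\z$, then
$\hat\z\to\widehat{\z^x}$ is a single relocation with base
$(\z,\om^{(-M(\z)-1)})$. Hence, wherever the left hand sides are defined
(the second on terraces in $\La$),
\begin{equation}\label{eq:F0}
v_x|\partial_xF^0|\le C_AE_{\La^c}Y,\qquad
\nabla_zF^0(\z)=\mathbb E\big[g_z(\z,\om^{(-M(\z)-1)})\big].
\end{equation}

Let $b_n=n^2(\|Y\|+1)^{1/2}$, so that $b_n=o(n^{5/2})$ and
$n^{3/2}\|Y\|=o(b_n)$. With $\varphi(t)=(2-|t|)_+\wedge1$, put
$$
F=\varphi\Big(\frac M{An^{3/2}}\Big)\big\{(F^0\vee(-b_n))\wedge b_n\big\}.
$$
Then
\begin{equation}\label{eq:dF}
v_x|\partial_xF|\le C_AE_{\La^c}Y+A^{-1}b_nn^{-3/2},
\end{equation}
which gives (a) with $Z=(C_AE_{\La^c}Y+b_nn^{-3/2})\wedge2b_n$.
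Relocations preserve $M$, so $|\nabla^\La_zF|\le|\nabla_z^\La F^0|$
where $\varphi>0$, and $\nabla^\La_zF=0$ elsewhere. Thus \eqref{eq:F0}
gives (b).

For (c) we use the Poincar\'e inequality for the simple exclusion
process,
$\mathrm{Var}(F|K)\le Cn^2\sum_{x,x+1\in\La}E[(\partial_xF)^2|K]$, see
\cite{KL}. By \eqref{eq:dF},
$$
E[\mathrm{Var}(F|K)]\le CA^{-2}b_n^2+o(b_n^2).
$$
Given $K$, the variable $M$ has mean zero and variance at most $Cn^3$.
So, for large $A$, both $F\ge0$ and $F\le0$ have conditional probability
at least $1/4$. It follows that the set
$\mathcal G=\{|M|\le An^{3/2},\ |F^0|<b_n\}$ satisfies
$\nu(\mathcal G^c)\le CA^{-2}+o(1)$.

By \eqref{eq:F0}, wherever $\nabla_zF^0$ is defined on a terrace in
$\La$, it differs from $E_{\La^c}g_z$ by at most
$C_AE_{\La^c}|g_z-E_{\La^c}g_z|$. This tends to zero in $L^2$, uniformly
in $|z|\le n$. Moreover $\nabla_z^\La F=\nabla_zF^0$ if the terrace
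$(x,y)$ of $z$ lies in $\La$ and $\z^x,\z^y\in\mathcal G$. For every $R$
and large $n$, this fails with probability at most
$Ce^{-cR}+2R\,\nu(\mathcal G^c)$. On the exceptional event we use
$|\nabla^\La_zF|\le|\nabla^\La_zF^0|$ and the integrability of $g^2$,
and (c) follows.
\end{proof}

The next lemma adds a square to an interval in a way that almost
preserves $\nu$.

\begin{lem}\label{lem:slot}
Let $I$ be an interval of $\ell\ge2$ sites. There are functions
$w_s\ge0$ $(s,s+1\in I)$ and $\Th_I$ of $\eta|_I$ with the following
properties. The weight $w_s$ vanishes unless $s$ is a valley,
$\sum_sw_s=1$ if $I$ contains a valley, and for every $h$
$$
E_I\Big[\sum_sw_s\partial_sh\Big]=E_I[\Th_Ih],\qquad
\|\Th_I\|\le C\ell^{-3/2}.
$$
\end{lem}

\begin{proof}
Let $I=[1,\ell]$, $t_s=(s\wedge(\ell-s))/\ell$, $V=\sum t_sv_s$ and
$P=\sum t_sp_s$. Put $w_s=t_sv_s/V$, with $0/0=0$. The identity holds
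with $\Th_I=\sum_s(w_s(\eta^s)-w_s(\eta))$, and $|\Th_I|\le\ell$. We may
assume that $\ell$ is large. Outside an event of probability
$e^{-c\ell}$ we have $V\ge c\ell$, and there
$$
\Th_I=\frac{P-V}V-\frac S{V^2}+O(\ell^{-2}),\qquad
S=\sum_st_sp_s\,\partial_sV .
$$
The variable $P-V=\sum_s(t_{s-1}-t_s)\eta_s$ has mean zero and norm
$O(\ell^{-1/2})$. The variables $S$ and $V$ are sums of bounded terms
with finite range of dependence, so their variances are $O(\ell)$.
Finally $E[S]=E[V^2]-E[PV]=-\mathrm{Cov}(P-V,V)=O(1)$. This proves the
bound.
\end{proof}

Let $r_n=\log^2n$ and $\mathcal R=[4n,5n]$. Given $x$ and $y\ge x+2$, we
write $F(\vs;\vs')$ for $F$ with $(\eta_x,\eta_{x+1})=\vs$ and
$(\eta_y,\eta_{y+1})=\vs'$. It is a function of the remaining sites. For
$\vs\in\{00,11\}$ put
$$
X=X^\vs_{x,y}=F(\vs;01)-F(\vs;10)-F(01;\vs)+F(10;\vs).
$$
Let $\hat X(S)$ be its coefficients in the orthonormal basis
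$\prod_{s\in S}(\eta_s-\a)/\sqrt{\a(1-\a)}$. Lemma \ref{lem:pot}(a)
gives only $\|X\|=o(n)$. We now show that the part of $X$ of low degree
is much smaller.

\begin{lem}\label{lem:hess}
Let $0\le x<y\le5n/2$, $2\le r=y-x\le r_n$ and $k\ge r$. Then
$$
\sum_S\hat X(S)^2\le C_Ak^2r^{4/3},
$$
where the sum is over the sets $S$ which are disjoint from $\mathcal R$
and have at most $k$ points in $(y+1,4n)$.
\end{lem}

\begin{proof}
Let $L$ be the largest integer with $2^{L+1}\le n$, and let
$0\le i<2k$. For $1\le j\le L$, let $I_j$ be the interval of $2^j$ sites
which starts at $y+2+(2k+i)2^j$ if $4k2^j\le n$, and at $4n+2^j$
otherwise. These intervals are disjoint, and $I_j$ lies within distance
$Ck2^j$ of $x$. Let $J=\bigcup_jI_j$. The sets $J\setminus\mathcal R$
are disjoint for different $i$. So each $S$ in the sum avoids $J$ for at
least $k$ values of $i$, and it suffices to prove, for each $i$, that
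\begin{equation}\label{eq:goalX}
\|E_JX\|\le C_Akr^{2/3}.
\end{equation}

Let $\partial^{(j)}F=\sum_sw_s\partial_sF$, where we use the weights of
Lemma \ref{lem:slot} for the first of the intervals
$I_j,I_{j+2},I_{j+4},\ldots$ that contains a valley. If there is none,
$\partial^{(j)}F=0$. This has probability at most $e^{-cn}$. Since
$|F|\le b_n$, it causes only exponentially small errors below, which we
omit. Let $\mathcal A_l$ be the event that this search reaches $I_l$,
and put $\Th_j=\sum_l1_{\mathcal A_l}\Th_{I_l}$. Then
$\|\Th_j\|\le C2^{-3j/2}$. If $\Th$ depends only on the intervals whose
index has the parity opposite to $j$, then
$$
E_J[\Th\,\partial^{(j)}F]=E_J[\Th\,\Th_jF].
$$

Put $R_j=\sum_l1_{\mathcal A_l}\sum_{z=x}^{\max I_l}|\nabla^\La_zF|$. By
\eqref{eq:tele}, for $x\le s\le y$,
$$
v_s|\partial_sF-\partial^{(j)}F|\le R_j,\qquad
|\partial^{(j)}F-\partial^{(j+2)}F|\le R_j+R_{j+2}.
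$$
We have $\nu(\mathcal A_l)\le e^{-c2^l}$ for $l>j$, and $\mathcal A_l$
is independent of $\Th$. Schwarz's inequality for $E_J$ and Lemma
\ref{lem:pot}(b) therefore give
\begin{equation}\label{eq:Rj}
\big\|E_J[|\Th|R_j]\big\|
\le C_A\|\Th\|\sum_l\nu(\mathcal A_l)^{1/2}k2^l\le C_Ak2^j\|\Th\|.
\end{equation}

Let $h_j=E_J[\Th_j\Th_{j+1}F]$. Since
$h_j-h_{j+1}=E_J[\Th_{j+1}(\partial^{(j)}F-\partial^{(j+2)}F)]$,
\eqref{eq:Rj} gives $\|h_j-h_{j+1}\|\le C_Ak2^{-j/2}$. Also
$\|h_{L-1}\|\le Cb_nn^{-3}\le Cn^{-1/2}$. Summing over the scales, we
get $\|h_j\|\le C_Ak2^{-j/2}$.

Now let $F_j=E_J[\Th_jF]=E_J[\partial^{(j)}F]$ and $x\le s\le y$. Since
$\partial_sF_j-h_j=E_J[\Th_j(\partial_sF-\partial^{(j+1)}F)]$, the bound
on $h_j$ and two more applications of \eqref{eq:Rj} give
$$
\|\partial_sF_j\|=\sqrt2\,\|v_s\partial_sF_j\|\le C_Ak2^{-j/2},\qquad
\|v_s(E_J[\partial_sF]-F_j)\|\le C_Ak2^j .
$$
Fixing the values of four sites changes a norm by at most a constant
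factor. We have $X=\partial_yF(\vs;10)-\partial_xF(10;\vs)$. So, by the
second bound, $E_JX$ is within $C_Ak2^j$ of
$F_j(\vs;10)-F_j(10;\vs)$ in norm. These two arguments of $F_j$ differ
by one transposition, which is a product of at most $2r$ adjacent ones.
By the first bound, $\|E_JX\|\le C_Ak(2^j+r2^{-j/2})$. Choosing $2^j$ of
the order of $r^{2/3}$, we obtain \eqref{eq:goalX}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:closed}]
Fix a non-decreasing function $\e(t)$ which is $C^2$ on $(0,\infty)$,
vanishes for $t\le0$, equals $t^{4/3}$ on $[0,1/2]$, and equals $1$ for
$t\ge1$. For $0<\de<1$ put
$$
\e_s=\e\Big(\frac{|s|-n}{\de n}\Big),\qquad\theta_s=1-\e_s,\qquad
\theta'_s=\theta_{s+1}-\theta_s .
$$
Let $T$ be the Markov operator which resamples each site $s$ from $\nu$
with probability $\e_s$, independently. It is symmetric in $L^2(\nu)$.
Let $G=TF$, with $F$ from Lemma \ref{lem:pot}. Then $G$ depends only on
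the sites $|s|<(1+\de)n$. Since
$\nabla_0\Ga_G=\sum_z\tau_{-z}\nabla_zG$, we have
\begin{equation}\label{eq:avg}
\Big\|\frac{\nabla_0\Ga_G}{2n+1}-g\Big\|
\le\frac1{2n+1}\sum_z\big\|\nabla_zG-1_{\{|z|\le n\}}g_z\big\| .
\end{equation}

Terraces longer than $r_n$ contribute $o(1)$ to the right hand side,
because $|G|\le b_n$ and the length of a terrace has exponential tails.
We consider only shorter terraces from now on. For $|z|\le n-\sqrt n$ we
then have $\nabla_zG=T\nabla^\La_zF$, and $\|Tg_z-g_z\|\to0$ uniformly.
These terms are therefore controlled by Lemma \ref{lem:pot}(c). It
remains to prove
\begin{equation}\label{eq:layer}
\sum_{|z|>n-\sqrt n}\|\nabla_zG\|\le C_A\de n+o(n).
\end{equation}
The proposition then follows by letting $n\to\infty$, $\de\to0$ and
$A\to\infty$ in this order. We treat $z>0$, where only
$z\le(1+\de)n+r_n$ matters. The map $\eta_s\mapsto1-\eta_{-s}$ preserves
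valleys and exchanges $\a$ with $1-\a$, so the other half is the same.

For a function $h$ of two adjacent sites $s,s+1$, a direct computation
gives
$$
Th(01)-Th(10)=\theta_s\,\mathsf dh+\theta_s'\,\mathsf d'h,
$$
where $\mathsf dh=h(01)-h(10)$ and
$\mathsf d'h=\a(h(11)-h(10))+(1-\a)(h(01)-h(00))$. Let $q_s$ be the law
of these two sites after resampling from the state $10$. Let $(x,y)$ be
a terrace of $\z$ of length $r$. Let $W=\{x,x+1,y,y+1\}$, and let $T'$
be the resampling outside $W$. Then
\begin{align*}
G(\z^y)-G(\z^x)=T'\sum_\vs\Big\{
&q_x(\vs)(\theta_y\mathsf d+\theta_y'\mathsf d')F(\vs;\cdot)\\
&-q_y(\vs)(\theta_x\mathsf d+\theta_x'\mathsf d')F(\cdot\,;\vs)\Big\}.
\end{align*}
Here $F$ may be replaced by $\bar F=E_{\mathcal R}F$, because $\e_s=1$
on $\mathcal R$. The difference
$\mathsf dF(\vs;\cdot)-\mathsf dF(\cdot\,;\vs)$ equals
$F(\z^y)-F(\z^x)$ for $\vs=10,01$, and $X^\vs_{x,y}$ for $\vs=00,11$.
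Replacing $q_y,\theta_y,\theta'_y$ by $q_x,\theta_x,\theta_x'$, we get
\begin{equation}\label{eq:three}
|G(\z^y)-G(\z^x)|\le T'|F(\z^y)-F(\z^x)|
+\e_{x+1}\sum_{\vs=00,11}|T'X^\vs_{x,y}|+C_\de r^2\la_x\,T'U .
\end{equation}
In the last term
$$
\la_x=n^{-4/3}(1+|x-n|)^{-2/3},\qquad
U=\max\big\{|D_s\bar F|+n|\bar F(\eta^{s,s'})-\bar F(\eta)|\big\},
$$
where $D_s\bar F$ is the value at $\eta_s=1$ minus the value at
$\eta_s=0$, and the maximum is over $s,s'\in W$ and all values of
$\eta|_W$. To obtain this term we used that
$|\theta'_s|\le C_\de/n$, $|\theta'_{s+1}-\theta'_s|\le C_\de\la_s$,
$\la_x\ge cn^{-2}$, and $\la_s\le Cr\la_x$ for $x\le s\le y$. We also
used that $\mathsf d'F(\vs;\cdot)-\mathsf d'F(\cdot\,;\vs)$ is a
combination of the differences $F(\vs;\vs')-F(\vs';\vs)$, each of which
comes from at most two transpositions in $W$.

We estimate separately the contributions to \eqref{eq:layer} of the
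three terms in \eqref{eq:three}. Let $\mathcal N$ be the event that
there is no valley in $[x+2,y-2]$.

\smallskip
\emph{First term.} The operator $T$ leaves $W$ unchanged with
probability at least $c$. So, by \eqref{eq:tele}, this term is at most
$C\sum_{s=x}^{y-1}T|\nabla^\La_sF|$. Its contribution to $|\nabla_zG|$
is at most the average of $CT|\nabla_s^\La F|$ over the terrace of $z$.
Terraces are disjoint, and $O(\de n)$ values of $z$ and $s$ are
involved. Schwarz's inequality and Lemma \ref{lem:pot}(b) bound the
total by $C_A\de n$.

\smallskip
\emph{Second term.} Write $\bar\e=\e_{x+1}$ and assume $\bar\e>0$. We
have $T'=T''T''$, where $T''$ has the parameters $\theta_s^{1/2}$. On
$\mathcal N$, either the first half of $[x+2,y-1]$ is vacant or the
second half is occupied. Hence
$T''1_{\mathcal N}\le Ce^{-c\bar\e r}$ and
$\|1_{\mathcal N}T'X\|^2\le Ce^{-c\bar\e r}\|T''X\|^2$. Since
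$\theta_s\le1-\bar\e$ for $s>x$, and $\theta_s=0$ on $\mathcal R$,
Lemma \ref{lem:hess} gives
$$
\|T''X\|^2=\sum_S\hat X(S)^2\prod_{s\in S}\theta_s
\le C_A\sum_{k\ge0}\bar\e(1-\bar\e)^k(k+r)^2r^{4/3}.
$$
Therefore
$\bar\e^2\|1_{\mathcal N}T'X\|^2\le C_Ar^{4/3}e^{-c\bar\e r}$. If
$z\ge n+2r_n$, then $\bar\e\ge c\e_z$ for all terraces containing $z$.
The contribution to $\|\nabla_zG\|^2$ is then at most
$$
C_A\sum_rr\cdot r^{-2}\cdot r^{4/3}e^{-c\e_zr}\le C_A\e_z^{-4/3}.
$$
It is at most $C_Ar_n^{4/3}$ for $n\le z<n+2r_n$, and zero for $z<n$.
Since $\e(t)^{-2/3}=t^{-8/9}$ is integrable at zero, the total is at
most $C_A\de n+o(n)$.

\smallskip
\emph{Third term.} Each valley survives the resampling with probability
at least $\a(1-\a)$. So $T'1_{\mathcal N}\le\Pi_{x,y}$, where
$$
\Pi_{x,y}=(1-\a(1-\a))^{\sharp\{\text{valleys in }[x+2,y-2]\}} .
$$
Thus $\|1_{\mathcal N}T'U\|\le\|U\|_*$, where
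$\|h\|_*^2=E[\Pi_{x,y}h^2]$. We claim that
\begin{equation}\label{eq:U}
\|U\|_*\le Crn\|Z\|_* .
\end{equation}

Write the transposition of $s,s'\in\La$ as a product of at most
$2|s-s'|$ adjacent ones, by carrying the first letter to the place of
the second and the second letter back. Each partial product changes the
number of valleys in any interval by a bounded amount, so it changes
$\Pi_{x,y}$ by a bounded factor. By Lemma \ref{lem:pot}(a),
$$
\|F(\eta^{s,s'})-F(\eta)\|_*\le C|s-s'|\,\|Z\|_* .
$$
This bounds the second part of $U$, because $\Pi_{x,y}$ does not depend
on $W$ or $\mathcal R$. For the first part, let $s'\in\mathcal R$. The
function
$$
E_{\mathcal R}\Big[\frac{1-\eta_{s'}}{1-\a}F|_{\eta_s=1}
-\frac{\eta_{s'}}\a F|_{\eta_s=0}\Big]
$$
is at most $CE_{\mathcal R}|F(\eta^{s,s'})-F(\eta)|$ in absolute value.
When we average over $s'$, both weights become $1+O(n^{-1/2})$ in $L^2$.
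So the average differs from $D_s\bar F$ by at most
$Cb_nn^{-1/2}\le CnZ$, and \eqref{eq:U} follows.

By \eqref{eq:U}, the contribution of the third term is at most
\begin{equation}\label{eq:third}
C_\de\,n\sum_{r\le r_n}r^3\sum_{x=0}^{3n}\la_x
E[\Pi_{x,x+r}Z^2]^{1/2}.
\end{equation}
We have $\sum\la_x\le C/n$, $\sum\la_x^2\le Cn^{-8/3}$ and
$E[\Pi_{x,x+r}]\le Ce^{-cr}$. Apply Hoeffding's inequality to each
residue class of $x$ modulo $r$. It shows that
$$
\sum_x\la_x\Pi_{x,x+r}\le Cn^{-1}(e^{-cr}+n^{-1/10})
$$
outside an event of probability $e^{-n^c}$. That event is negligible
because $Z\le2b_n$. By Schwarz's inequality in $x$, \eqref{eq:third} is
at most $C_\de\|Z\|+o(1)=o(n)$. This completes the proof of
\eqref{eq:layer}.
\end{proof}

We now draw the consequences for the mobility.

\begin{prop}\label{prop:mob}
Assertion {\rm(i)} of Theorem \ref{thm:main} holds. For closed $g$ and
local $F$,
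\begin{equation}\label{eq:FD}
\big|E[\k_0g(1+\nabla_0\Ga_F)]-\si(\a)E[g]\big|
\le\sqrt{\k_+}\,\|g\|\,\big(Q_\a(F)-\si(\a)\big)^{1/2}.
\end{equation}
For every $\e\in(0,1/2)$ there is one local function $F$ such that
$Q_\a(F)\le\si(\a)+\e$ for all $\a\in[\e,1-\e]$, and
$Q_\a(F)\le\k_++1$ for all $\a\in(0,1)$.
\end{prop}

\begin{proof}
By shift invariance,
$\|g\|^2=\sum_rr^{-1}E[\xi(\z^0,\z^r)^2;(0,r)\text{ is a terrace}]$ for
closed $g$. Lemma \ref{lem:bent} then gives
$\|g\|^2\le3\k_-^{-1}E[\k_0g^2]$. So $E[\k_0g^2]^{1/2}$ is an equivalent
norm on the closed forms, and Proposition \ref{prop:closed} gives
\begin{equation}\label{eq:min}
\si(\a)=\min\{E[\k_0g^2];\ g\text{ closed},\ E[g]=1\}.
\end{equation}
The bounds on $\si$ follow. With respect to $\k_0\,d\nu$, the minimizer
$g^*$ is orthogonal to all closed forms of mean zero. Thus
$E[\k_0gg^*]=\si(\a)E[g]$ and
$E[\k_0(1+\nabla_0\Ga_F-g^*)^2]=Q_\a(F)-\si(\a)$, which proves
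\eqref{eq:FD}.

The functions $\k_0$ and $\nabla_0\Ga_F$ are bounded, and continuous at
$\nu_\a$-almost every point. Hence $Q_\a(F)$ is continuous in $\a$, and
$\si$ is upper semicontinuous. Let $\a_i\to\a$, and let $g_i^*$ be the
minimizers. Along a subsequence, $g_i^*d\nu_{\a_i}$ converges weakly to
$g\,d\nu_\a$ with $g\in L^2(\nu_\a)$. The linear identities defining
closedness pass to the limit, and $E[g]=1$. We also have
$E[\k_0g^2]=\sup_hE[\k_0(2gh-h^2)]\le\liminf\si(\a_i)$, where $h$ ranges
over local functions. By \eqref{eq:min}, $\si$ is lower semicontinuous.

By continuity, there are finitely many local functions $F_j$, and smooth
functions $\varphi_j\ge0$, such that $Q_\a(F_j)\le\si(\a)+\e/2$ on the
support of $\varphi_j$, and $\sum\varphi_j\le1$ with equality on
$[\e,1-\e]$. By convexity, the function $\sum_j\varphi_j(\a)F_j$
satisfies both required bounds with $\e/2$ to spare.

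To remove its dependence on $\a$, let $\bar\eta$ be the average of
$\eta$ over $[-\ell,\ell]$, and put $F=\sum_j\varphi_j(\bar\eta)F_j$. An
adjacent exchange changes only two translates of $\bar\eta$, each by
$O(1/\ell)$. Therefore
$\partial_0\Ga_F=\sum_j\varphi_j(\bar\eta)\partial_0\Ga_{F_j}+O(1/\ell)$.
By shift invariance, $\|\nabla_0\Ga\|\le2\|\partial_0\Ga\|$ for every
formal sum $\Ga$ of this kind. So $\nabla_0\Ga_F$ is within
$C\ell^{-1/2}$ of $\sum_j\varphi_j(\a)\nabla_0\Ga_{F_j}$ in
$L^2(\nu_\a)$, uniformly in $\a$. It remains to take $\ell$ large.
\end{proof}

\section{States with small Dirichlet form}

Let $\Si_N^0\subset\Si_N$ be the set of configurations with the same $K$
and $M$ as $\eta^N_0$. A \emph{state} is a probability vector $f$ on
$\Si^0_N$, extended by zero. We write $E_f$ for its expectation, and put
$\cE_N(f)=N^3\cD(\sqrt f)$. We call a sequence of states $f_N$, possibly
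defined only along a subsequence, \emph{regular} if
$\cE_N(f_N)\to\cE<\infty$ and $\pi^N$ converges in probability under
$f_N$ to a non-random $\rho$. Then $\rho\in\cM_0$.

For $H\in C^\infty([0,1])$ and a local function $F$, let
$$
\cH_N=\lan\pi^N,H\ran+\frac1{N^3}\sum_{x=1}^NH''\Big(\frac xN\Big)\tau_xF .
$$
The functions $N^3\nabla_z\cH_N$ are uniformly bounded. On terraces of
bounded length, and for $z/N$ in a compact subset of $(0,1)$,
\begin{equation}\label{eq:gradH}
N^3\nabla_z\cH_N=H''(z/N)\,(1+\tau_z\nabla_0\Ga_F)+o(1).
\end{equation}

For a state $f$, we define two measures on $[0,1]\times\Si$:
$$
m_N=\frac1N\sum_{\z,z}\frac{f(\z^x)+f(\z^y)}2\,\de_{(z/N,\tau_z\z)},
\qquad
j_N=N\sum_{\z,z}\nabla_zf(\z)\,\de_{(z/N,\tau_z\z)} .
$$
Here $\z\in\Si_N$, and $z$ runs over the points which lie in some
terrace $(x,y)$ of $\z$. The measure $j_N$ describes the current. By
\eqref{eq:count}, the mass of $m_N$ is bounded. By Schwarz's inequality
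and Lemma \ref{lem:bent},
\begin{equation}\label{eq:CS}
\int|h|\,d|j_N|\le C\Big(\cE_N(f)\int h^2dm_N\Big)^{1/2}.
\end{equation}
Since $E_f[N^4L_N\cH_N]=-N\sum_{\z,z}\k_z\nabla_zf\cdot N^3\nabla_z\cH_N$,
every state satisfies
\begin{equation}\label{eq:apriori}
|E_f[N^4L_N\cH_N]|\le C_{H,F}\,\cE_N(f)^{1/2}.
\end{equation}

\begin{prop}\label{prop:static}
There is a constant $C_0$, depending only on $\k_\pm$, such that every
regular sequence satisfies $\cI(\rho)\le C_0\cE$ and
\begin{align*}
&\limsup_{N\to\infty}\big|E_{f_N}[N^4L_N\cH_N]+\Xi_H(\rho)\big|\\
&\qquad\le C_0\|H''\|_\infty\sqrt{\cE}\,
\max_{u\in[0,1]}\big(Q_{\rho(u)}(F)-\si(\rho(u))\big)^{1/2}.
\end{align*}
\end{prop}

\begin{proof}
We write $f=f_N$ and $\chi=\rho(1-\rho)$, and pass to subsequences when
necessary.

\smallskip
\emph{Step 1: local equilibrium.} We show that, for local $h$ and
continuous $H_1$,
\begin{equation}\label{eq:LE}
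\frac1N\sum_xH_1\Big(\frac xN\Big)\tau_xh\ \to\
\int_0^1H_1(u)E_{\nu_{\rho(u)}}[h]\,du\qquad\text{in probability.}
\end{equation}
Call a function \emph{slow} if it is bounded and varies by $O(1/N)$ when
one site is changed. Fix $\e>0$ and a finite set $S\not\ni0$. Let
$\Phi_x=\Psi_x\prod_{s\in S}\eta_{x+s}$, where $|\Psi_x|\le1$ and
$\Psi_x$ is slow uniformly in $x$. We claim that, uniformly in
$1\le k\le\e N$ with $k\notin S$,
\begin{equation}\label{eq:swap}
\Big|E_f\Big[\frac1N\sum_{x\le N-k}\Phi_x(\eta_x-\eta_{x+k})\Big]\Big|
\le C\sqrt\e+o(1).
\end{equation}

Let $e^+_x=\eta_x(1-\eta_{x+k})$, $e^-_x=(1-\eta_x)\eta_{x+k}$ and
$\bar e^\pm=N^{-1}\sum_{x\le N-k}e^\pm_x$. Then
$|\bar e^+-\bar e^-|\le\e$. The weight
$w=(\bar e^++\bar e^-+\sqrt\e)^{-1}$ is slow. By \eqref{eq:long} with
$\phi=\sqrt f$,
$$
\big|E_f[w\,\Phi_x(e^+_xe^-_y-e^-_xe^+_y)]\big|
\le C\e^{-1/2}\frac kN+o(1)
$$
whenever $|x-y|>k+\max_{s\in S}|s|$. The remaining $y$ form a fraction
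$O(\e)$ of all sites. Averaging over $y$, we get
$$
\big|E_f[w\,(\bar e^++\bar e^-)\,\Phi_x(e^+_x-e^-_x)]\big|
\le C\sqrt\e+o(1).
$$
Now $e^+_x-e^-_x=\eta_x-\eta_{x+k}$ and
$w(\bar e^++\bar e^-)=1-\sqrt\e\,w$, while
$wN^{-1}\sum_x|e^+_x-e^-_x|\le1$. This proves \eqref{eq:swap}.

Averaging \eqref{eq:swap} over $k$ replaces $\eta_x$ by its average over
a block of length $\e N$, and this average is slow. Let $h$ be a
monomial, and replace its factors one after another. Let $\Delta$ be the
resulting change in the left hand side of \eqref{eq:LE}. We obtain
$|E_f[\Psi\Delta]|\le C\sqrt\e+o(1)$ for every slow $\Psi$ with
$|\Psi|\le1$. Since $\Delta$ is itself slow,
$E_f[\Delta^2]\le C\sqrt\e+o(1)$. Letting $N\to\infty$ and then
$\e\to0$ gives \eqref{eq:LE}.

\smallskip
\emph{Step 2: $\chi$ does not vanish identically.} Suppose that $\rho$
takes only the values $0$ and $1$. As $\rho$ is not frozen, it has
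Lebesgue points $u_1<u_2<u_3$ with $\rho(u_1)=\rho(u_3)\ne\rho(u_2)$.
Let $s>0$ be small. Follow arithmetic progressions with step $s$ from
near $u_1$ to near $u_2$, and from near $u_2$ to near $u_3$. This shows
that the pair $(\rho(u),\rho(u+s))$ takes each of the values $(1,0)$ and
$(0,1)$ on a set of positive measure, with the intervals $[u,u+s]$ on
opposite sides of $u_2$.

Since $\rho$ takes only extreme values, $E_f[\pi^N]$ converges to $\rho$
in $L^1$. So for $k=\lfloor sN\rfloor$ we can choose $x$ and $y$ such
that the event $\mathcal A$ in \eqref{eq:long} has probability tending
to one. With $\phi=\sqrt f$, the left hand side of \eqref{eq:long} then
tends to $1$, while the right hand side is at most $Cs^2\cE+o(1)$. This
is impossible for small $s$.

\smallskip
\emph{Step 3: the mean current.} By \eqref{eq:CS}, we may assume that
$j_N$ converges weakly to a finite signed measure $j$. Let $\la$ be the
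marginal of $j$ on $[0,1]$, and put $\bar\la(u)=\la([0,u])$. For
$H_1,H_2\in C_c^\infty(0,1)$ let $h_{xy}=H_1(x/N)H_2(y/N)$. We have the
exact identity
\begin{equation}\label{eq:exact}
\frac1N\sum_\z\sum_{x,y}h_{xy}v_x(\z)v_y(\z)\big(f(\z^y)-f(\z^x)\big)
=\frac1NE_f\Big[\sum_{|x-y|\ge2}h_{xy}(v_xp_y-p_xv_y)\Big].
\end{equation}

On the right, the summand $v_xp_y-p_xv_y$ is antisymmetric. So adding
the terms with $|x-y|\le1$ changes the value by $O(1/N)$. This summand
equals $v_x(\eta_{y+1}-\eta_y)-(\eta_{x+1}-\eta_x)v_y$. By summation by
parts and \eqref{eq:LE}, the right hand side converges to
$$
\lan H_1,\chi\ran\lan H_2,\rho'\ran-\lan H_2,\chi\ran\lan H_1,\rho'\ran,
$$
where $\rho'$ is the distributional derivative.

By \eqref{eq:tele}, the left hand side equals
$$
N\sum_{\z,z}\nabla_zf(\z)\cdot
\frac1{N^2}\sum_{x\le z<y}(h_{xy}-h_{yx})v_x(\z)v_y(\z).
$$
By \eqref{eq:LE}, the last factor converges in probability, uniformly in
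$z$, to the same expression with $v_x$ replaced by $\chi$ and the sums
by integrals. This limit is a continuous function of $z/N$. By
\eqref{eq:count} the convergence holds in $L^2(m_N)$, so \eqref{eq:CS}
allows us to make the replacement. The left hand side therefore
converges to
$$
\iint H_1(u)H_2(u')\chi(u)\chi(u')
\big(\bar\la(u')-\bar\la(u)\big)\,du\,du'.
$$

Comparing the two limits, we find
$$
\lan H_1,\chi\ran\lan H_2,\rho'-\chi\bar\la\ran
=\lan H_2,\chi\ran\lan H_1,\rho'-\chi\bar\la\ran .
$$
By Step 2, this means that $\rho'=\rho(1-\rho)(\bar\la+\text{const})$.
The last factor is bounded. Hence $\rho$ is Lipschitz, and by Gronwall's
lemma it takes neither of the values $0$ and $1$ on $[0,1]$. Moreover
$\mu''=\la$ on $(0,1)$.

\smallskip
\emph{Step 4: the local structure of the current.} Since $\rho$ is
bounded away from $0$ and $1$, \eqref{eq:count} and \eqref{eq:LE} show
that the terraces longer than $R$ have $m_N$-mass at most
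$Ce^{-cR}+o(1)$. To the shorter terraces we apply \eqref{eq:LE} and the
invariance of $\nu_\a$ under exchanges. It follows that $m_N$ converges
weakly to $m=du\,\nu_{\rho(u)}(d\z)$. By \eqref{eq:CS}, $j=g\,m$ with
$\int g^2dm\le C\cE$. By \eqref{eq:CS} again,
$\int h\,dj_N\to\int h\,dj$ for every bounded $h$ that is continuous
$m$-almost everywhere.

The gradient $\nabla_zf$ is constant on terraces and sums to zero along
cycles. Multiply a translate of one of these identities by a local
function, as in Section 4, and by $H_1(x/N)$. Sum over the translations
$x$ and let $N\to\infty$. This shows that $g(u,\cdot)$ is closed under
$\nu_{\rho(u)}$ for almost every $u$. By Step 3, its mean is
$\mu''(u)$. In particular $\cI(\rho)\le\int g^2dm\le C\cE$. Finally,
\eqref{eq:gradH} gives
$$
E_f[N^4L_N\cH_N]\ \to\ -\int_0^1H''(u)\,
E_{\nu_{\rho(u)}}\big[\k_0\,g(u,\cdot)(1+\nabla_0\Ga_F)\big]\,du ,
$$
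and the proposition follows from \eqref{eq:FD}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Assertion (i) is contained in Proposition \ref{prop:mob}. The uniform
measure on $\Si_N^0$ is reversible, and the initial law has density at
most $2^N$ with respect to it. The Feynman--Kac formula (\cite{KL},
Appendix 1) therefore gives, for every function $V$ and all $s<t$,
\begin{equation}\label{eq:FK}
\mathbb E\exp\Big(N\int_s^tV(\eta^N_{t'})\,dt'\Big)
\le2^N\exp\Big(N(t-s)\sup_f\{E_f[V]-\cE_N(f)\}\Big).
\end{equation}
The next lemma shows that only regular sequences matter in this
supremum.

\begin{lem}\label{lem:loc}
Let $\ga>0$ and $\ga'\ge0$. Let $V_N$ be functions such that
$E_f[V_N]\le C(1+\cE_N(f)^{1/2})$ for all states $f$, and
$\limsup E_{f_N}[V_N]\le\ga'+\ga\cE$ for all regular sequences. Then,
for every $t$,
$$
\lim_{N\to\infty}\P\Big(\int_0^tV_N(\eta^N_s)\,ds>\ga't+\ga\Big)=0 .
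$$
\end{lem}

\begin{proof}
We apply \eqref{eq:FK} to $V_N/\ga$. Since $\log2<1$, it suffices to
show that
$$
\limsup_{N\to\infty}\sup_f\{E_f[V_N]-\ga\cE_N(f)\}\le\ga' .
$$
We use the IMS localization formula. Given $\de>0$, choose finitely many
functions $\varphi_i$ on $\cM$ with $\sum\varphi_i^2=1$ and with
supports of diameter at most $\de$. We take each $\varphi_i$ to be a
smooth function of finitely many $\lan\rho,H\ran$ with smooth $H$. A
jump across a terrace of length $r$ changes $\varphi_i(\pi^N)$ by
$O(rN^{-3})$. By \eqref{eq:count},
$$
\sum_i\cD\big(\varphi_i(\pi^N)\sqrt f\big)\le\cD(\sqrt f)+C_\de N^{-5}.
$$
So, up to an error $C_\de N^{-2}$, the supremum is attained by a state
under which $\pi^N$ stays in a set of diameter $\de$. Let $\de\to0$
slowly with $N$. If the upper limit exceeded $\ga'$, the first
assumption would keep $\cE_N$ bounded along these states. By compactness
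of $\cM$ we could then extract a regular sequence, which would violate
the second assumption.
\end{proof}

\emph{Tightness.} By \eqref{eq:count}, the process
\begin{equation}\label{eq:mart}
\cH_N(\eta^N_t)-\cH_N(\eta^N_0)-\int_0^tN^4L_N\cH_N(\eta^N_s)\,ds
\end{equation}
is a martingale with variance $O(t/N)$, and $|N^4L_N\cH_N|\le CN^2$.
Take $F=0$, and apply \eqref{eq:FK} and \eqref{eq:apriori} to
$\pm(t-s)^{-1/2}N^4L_N\cH_N$. We obtain a constant $C$ such that
$$
\P\Big(\Big|\int_s^tN^4L_N\cH_N\,dt'\Big|>C\sqrt{t-s}\Big)\le2e^{-N}.
$$
A union bound over $s,t\in N^{-3}\Z$ in a bounded interval shows that
$\lan\rho^N_t,H\ran$ is tight, with continuous limits. Since $\cM$ is
compact, $\rho^N$ is tight. Let $\mathbb Q$ be a limit point. It is
concentrated on continuous paths in $\cM_0$ starting from $\rho_0$.

\smallskip
\emph{Energy estimate.} On the set $\{\cI\le A\}$, the function $\mu$ is
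the sum of an affine function and a function that is bounded in $H^2$.
The affine parts are bounded too, since otherwise a sequence in $\cM_0$
would converge to a frozen profile. Thus $\{\cI\le A\}$ is compact, its
elements are uniformly bounded away from $0$ and $1$, and $\Xi_H$ is
continuous on it. In particular $\cI$ is lower semicontinuous, so it is
an increasing limit of continuous functions $\Psi\ge0$ on $\cM$. By
Proposition \ref{prop:static}, Lemma \ref{lem:loc} applies to
$V_N=\Psi(\pi^N)$ with $\ga=C_0$ and $\ga'=0$. By monotone convergence,
\begin{equation}\label{eq:energy}
\int_0^\infty\cI(\rho_t)\,dt\le C_0\qquad\mathbb Q\text{-a.s.}
\end{equation}

\emph{The equation.} Fix $H$ and a large $A$. We have
$|\Xi_H|\le C_H\sqrt\cI$. By Tietze's theorem, there is a continuous
function $\Psi$ on $\cM$ which equals $\Xi_H$ on $\{\cI\le A\}$ and
satisfies $|\Psi|\le C_H\sqrt A$. Wherever $\cI$ is finite,
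\begin{equation}\label{eq:Tietze}
|\Psi-\Xi_H|\le2C_HA^{-1/2}\,\cI .
\end{equation}
Choose $\e\le1/A$ such that all profiles in $\{\cI\le A\}$ take values
in $[\e,1-\e]$, and take $F$ from Proposition \ref{prop:mob}.

Consider a regular sequence. If $\cI(\rho)\le A$, the right hand side in
Proposition \ref{prop:static} is at most $C_H\sqrt{\cE/A}$. If
$\cI(\rho)>A$, it is at most $C_H\sqrt\cE$, and $C_0\cE>A$. Together
with \eqref{eq:Tietze}, both cases give
$$
\limsup_{N\to\infty}\big|E_{f_N}[N^4L_N\cH_N+\Psi(\pi^N)]\big|
\le\ga(1+\cE),\qquad\ga=C_H'A^{-1/2}.
$$
We apply Lemma \ref{lem:loc} with both signs and with $\ga'=\ga$. The
martingale \eqref{eq:mart} vanishes in the limit, and
$\cH_N=\lan\pi^N,H\ran+O(N^{-2})$. Therefore
$$
\Big|\lan\rho_t-\rho_0,H\ran+\int_0^t\Psi(\rho_s)\,ds\Big|\le\ga(t+1)
\qquad\mathbb Q\text{-a.s.}
$$
We let $A\to\infty$ and use \eqref{eq:energy} and \eqref{eq:Tietze}.
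This gives \eqref{eq:weak} for countable dense sets of $t$ and $H$, and
hence for all of them. Assertion (ii) is proved.

\smallskip
\emph{Uniqueness.} For a weak solution put
\begin{equation}\label{eq:w}
w_t(u)=\int_0^u(u-s)(\rho_t-\b)(s)\,ds .
\end{equation}
Since $\rho_t$ and $\b$ belong to $\cM_0$, we have $w_t\in H^2_0(0,1)$.
Equation \eqref{eq:weak} says that
$\partial_tw=-\si(\rho)\mu''\in L^2(dt\,du)$. If $\si$ is constant, two
solutions satisfy, for almost every $t$,
$$
\frac12\frac d{dt}\|w^1_t-w^2_t\|_{L^2}^2
=-\si\lan\mu^1_t-\mu^2_t,\rho^1_t-\rho^2_t\ran\le0 .
$$
So they coincide, and (ii) gives the convergence.

If $\k\equiv1$, then
$Q_\a(F)=1+E_{\nu_\a}[(\nabla_0\Ga_F)^2]$, so that $\si\equiv1$. This
proves (iii). \qed

\medskip
A second example has $\k=0$ on bent terraces. On a straight terrace, let
$\k$ be one plus the number of bent relocations which use it in Lemma
\ref{lem:bent}. Then (A1) and (A2) hold. Decomposing the bent
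relocations, we see that $E_{\nu_\a}[\k_0g]=E_{\nu_\a}[g]$ for all
closed $g$. Hence $Q_\a(F)=1+E_{\nu_\a}[\k_0(\nabla_0\Ga_F)^2]$, and
again $\si\equiv1$.

\section{Proof of Corollary \ref{cor:V} and relaxation to Vershik curves}

For $\rho\in\cM_0$ let
$$
S(\rho)=\int_0^1\Big\{\rho\log\frac\rho\b
+(1-\rho)\log\frac{1-\rho}{1-\b}\Big\}du .
$$
The function $\log(\b/(1-\b))$ is affine. So $S(\rho)$ is the value of
$\int\{\rho\log\rho+(1-\rho)\log(1-\rho)\}du$ at $\rho$ minus its value
at $\b$, and $S\le\log2$. Pinsker's inequality gives
$S(\rho)\ge2\|\rho-\b\|_{L^2}^2$.

Regard $S$ as a function of the variable $w$ in \eqref{eq:w}, and extend
it by $+\infty$. It is then convex and lower semicontinuous on
$L^2(0,1)$. When $\cI(\rho)<\infty$, the function $\mu''$ is a
subgradient. We use the following chain rule (\cite{Br}, Lemme 3.3): if
a curve in a Hilbert space has a square integrable derivative, and
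admits a square integrable family of subgradients of such a function,
then the function is absolutely continuous along the curve, and its
derivative is the inner product of the two. Thus every weak solution
satisfies
\begin{equation}\label{eq:diss}
\frac d{dt}S(\rho_t)=-\int_0^1\si(\rho_t)(\mu_t'')^2du
\le-\frac{\k_-}3\cI(\rho_t).
\end{equation}
By convexity and the inequality $\|w\|_{L^2}\le\pi^{-2}\|w''\|_{L^2}$,
$$
S(\rho)\le\lan\mu,\rho-\b\ran=\lan\mu'',w\ran
\le\pi^{-2}\cI(\rho)^{1/2}\big(S(\rho)/2\big)^{1/2}.
$$
Hence $2\pi^4S\le\cI$. With \eqref{eq:diss} this gives
$$
\|\rho_t-\b\|_{L^2}\le e^{-\pi^4\k_-t/3}.
$$
The left hand side bounds the uniform distance between the height
functions. By Theorem \ref{thm:main}(ii), this bound holds almost surely
under every limit point, and Corollary \ref{cor:V} follows. \qed

\medskip
We end by writing the equation in terms of the shape. For
$\psi(t,u)=\int_u^1\rho_t$, equation \eqref{eq:PDE} takes the form of a
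surface diffusion equation,
$$
\partial_t\psi=\partial_u\Big\{\si(-\psi')\,
\partial_u\frac{\psi''}{\psi'(1+\psi')}\Big\}.
$$
By \eqref{eq:diss}, its stationary solutions are those for which the
quotient is a constant $b$, that is,
$$
\psi''-b\,\psi'(1+\psi')=0 .
$$
This is the equation of the Vershik curves found in \cite{FS} and
\cite{F1}. In the non-conservative dynamics of \cite{FS} the constant is
determined by the jump rates. Here it is selected by the height and the
area of the initial diagram.

\end{document}
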